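\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ii}{\mathrm i}
\newcommand{\Cy}{\mathsf C}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\sgn}{sgn}

\title{Three critical Ising half-planes order at every coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if $N\ge3$ critical Ising half-planes are glued to a common line, then this line has long-range order, however weak the gluing. This confirms a prediction made in 1991 by Cardy and by Igl\'oi, Turban and Berche. In particular, the homogeneous Ising model on the three-page book is magnetized at its critical point. For three pages, order was known only for a large coupling along the line. The proof identifies two of the pages with a $1/r^2$ chain, and shows that the third page screens this chain.
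\end{abstract}

\maketitle

\section{Setting}

A one-dimensional system can order when its interaction decays like $1/r^2$, and it then does so discontinuously \cite{FS82,ACCN88,IN88}; see \cite{Bha26} for recent work on the size of the jump. Such interactions arise naturally on a line attached to a critical planar medium. Duminil-Copin, Garban and Tassion developed one renormalization scheme for both situations. In \cite{DGTa} they apply it to the chain itself. In \cite{DGTb} they apply it to the \emph{book}, which consists of $N$ half-planes (the \emph{pages}) glued along a line (the \emph{spine}).

Their scheme needs a spine which is already almost ordered at some initial scale. For the Ising book, physics predicts that no such assumption is needed. The coupling between the pages is marginal, and it should grow under renormalization as soon as $N>2$. Three critical pages should therefore order the spine even when they are barely attached to it \cite{Car91,ITB91}. The same phenomenon governs the R\'enyi entropies of the critical Ising chain \cite{SMP10}, and its quantum version for $N=3$ is the two-channel Kondo effect \cite{Tsv13}. In this paper we prove that the spine orders at every coupling.

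Let $\HH=\Z\times\{1,2,\dots\}$ and $\beta_c=\frac12\log(1+\sqrt2)$. The spine carries spins $s_x=\pm1$, $x\in\Z$. The page $a\in\{1,\dots,N\}$ carries spins $\sigma^a_v=\pm1$, $v\in\HH$, and we write $\sigma^a_x$ for its boundary spin $\sigma^a_{(x,1)}$. For $g>0$ and $J\ge0$, consider the formal weight
\[
\exp\Big[\beta_c\sum_{a=1}^N\sum_{v\sim w}\sigma^a_v\sigma^a_w+g\sum_{a=1}^N\sum_{x\in\Z}s_x\sigma^a_x+J\sum_{x\in\Z}s_xs_{x+1}\Big].
\]
The edges with coupling $g$ are called \emph{rungs}. The homogeneous model corresponds to $g=J=\beta_c$. All infinite-volume states below are limits of finite-volume states with free boundary conditions. These limits exist by Griffiths' inequalities. We denote the state of the book by $\av{\cdot}_{N,g,J}$ and set
\[
M(N,g,J):=\inf_{x\in\Z}\av{s_0s_x}_{N,g,J}.
\]

\section{Long-range order on the book}

\subsection{Statement of the result.}

\begin{theorem}\label{thm:main}
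The following two properties hold.
\begin{itemize}
\item[(i)] There exists $C<\infty$ such that for every $N\ge3$, $g>0$ and $J\ge0$,
\[
M(N,g,J)\ge\exp[-C(1+g^{-8})]>0 .
\]
\item[(ii)] For every $N$, there exists $c>0$ such that $M(N,g,0)\le\exp[-cg^{-2}]$ for all small enough $g$.
\end{itemize}
\end{theorem}

Long-range order implies that the spine has a positive spontaneous magnetization at $\beta_c$. In the terminology of \cite{DGTb}, the phase transition of the book is thus discontinuous. This was proved in \cite{DGTb} when $N$ is large, and for $N=3$ when $J$ is large. To our knowledge, (i) is new for the homogeneous three-page book, and it is new for weak rungs whatever the number of pages. Three pages are needed: for $N=2$ the spine is a defect line in the plane, along which correlations decay like a power \cite{Bar79,MP80}.

Item (ii) is a simple mean-field bound. It shows that the order in (i) is invisible to all orders of perturbation theory in $g$. The predicted behaviour is $\log(1/M)\asymp g^{-2}$, so we do not claim that the exponent $8$ is sharp.

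\subsection{Notation.}\label{sec:notation}

Let $\av{\cdot}_\HH$ be the critical state of a single page, with no rungs, and let $\Gamma(n)=\av{\sigma_0\sigma_n}_\HH$. We write $\sigma_A=\prod_{x\in A}\sigma_x$, and similarly $s_A$. We use three classical facts about the boundary spins of a page.
\begin{itemize}
\item[(F1)] Their correlations are Pfaffian \cite{GBK78}: if $A\subset\Z$ has even cardinality, then $\av{\sigma_A}_\HH=\Pf\big(\sgn(y-x)\Gamma(|y-x|)\big)_{x,y\in A}$.
\item[(F2)] $\Gamma(n)=\alpha n^{-1}+\alpha'n^{-3}+O(n^{-5})$, where $\alpha=(1+\sqrt2)/\pi$ and $\alpha'$ is a constant.
\item[(F3)] In a uniform boundary field $h\in(0,\frac12]$, their magnetization is at most $C_0h\log(1/h)$.
\end{itemize}
The last two facts come from the exact solution of McCoy and Wu \cite{MW67}. For (F2), integrate by parts in their formula, which can be written as
\[
\Gamma(n)=\frac{1+\sqrt2}{2\pi}\int_0^{2\pi}\frac{\cos(k/2)\,\sin(nk)}{\sqrt2\sin(k/2)+\sqrt{1+\sin^2(k/2)}}\,dk .
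\]

By Griffiths' inequalities, lowering couplings lowers $M$. To prove (i), we may therefore assume that $N=3$, $J=0$ and $g\le\beta_c$, and we may delete rungs. Set
\[
t=\tanh g,\qquad K=\lceil K_0/t^2\rceil,\qquad \lambda=\alpha t^2/K,
\]
where $K_0$ is a large absolute constant. Note that $\lambda\asymp g^4$ and $\lambda\le1/K$. We keep only the rungs whose abscissa is a multiple of $K$. Except in Section~\ref{sec:upper}, the symbols $s_i$ and $\sigma_i$ now denote the spins at abscissa $Ki$. The letter $C$ denotes constants which do not depend on $g$.

Introduce the antisymmetric Toeplitz matrix
\[
\kappa_{ij}=\sgn(j-i)\,t^2\,\Gamma(K|j-i|),\qquad i,j\in\Z .
\]
For a matrix $Q$, we write $Q_A$ for its principal submatrix indexed by $A$. By (F1),
\begin{equation}\label{eq:pf}
t^{|A|}\av{\sigma_A}_\HH=\Pf\kappa_A ,
\end{equation}
where both sides vanish if $|A|$ is odd. By (F2), for $r\ge1$,
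\[
\kappa_{0r}=\lambda\Big(\frac1r+\frac{\alpha'}{\alpha K^2r^3}+O(K^{-4}r^{-5})\Big).
\]
On $(0,2\pi)$, we have $2\sum_{r\ge1}r^{-1}\sin rk=\pi-k$, and $\sum_{r\ge1}r^{-3}\sin rk$ is a polynomial. Hence $\sum_r\kappa_{0r}e^{\ii rk}=\ii\lambda H(k)$ on $(0,2\pi)$, where $H$ is real and satisfies
\begin{equation}\label{eq:symbol}
\|H-(\pi-k)\|_{C^3[0,2\pi]}\le CK^{-2},\qquad H(0)=\pi,\qquad H(2\pi-k)=-H(k).
\end{equation}
The constant in \eqref{eq:symbol} does not depend on $K_0$. If $K_0$ is large enough, we get
\begin{equation}\label{eq:kappa}
\|\kappa\|_{\ell^2\to\ell^2}\le1\qquad\text{and}\qquad\kappa_{0r}\ge\lambda/(2r)\quad\text{for }r\ge1 .
\end{equation}

Finally, let $\av{\cdot}_2$ be the state of the system formed by the spine, the pages $1$ and $2$, and their rungs at all multiples of $K$. For a finite set $X\subset\Z$, let $\partial X=X\triangle(X+1)$ and
\[
Z(X):=\av{s_{\partial X}}_2>0 .
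\]

\subsection{Proof of Theorem~\ref{thm:main}(i).}

We regard $Z(X)$ as the Boltzmann weight of an auxiliary chain whose spins are $-1$ on $X$ and $+1$ elsewhere. Passing to such a chain is in the spirit of Anderson, Yuval and Hamann \cite{AYH70}. Treating two pages exactly and the third one separately parallels the approach of Emery and Kivelson to the two-channel Kondo model \cite{EK92}.

The following proposition says that the auxiliary chain is a $1/r^2$ ferromagnet, uniformly in the configuration. It is proved in Section~\ref{sec:chain}.

\begin{proposition}\label{prop:chain}
If $K_0$ is large enough, then for every finite $Y\subset\Z$ and all distinct $x,y\notin Y$,
\[
0\le\log\frac{Z(Y\cup\{x,y\})\,Z(Y)}{Z(Y\cup\{x\})\,Z(Y\cup\{y\})}\le\frac{12}{|x-y|^2}+\frac9\lambda\,\mathbf 1_{|x-y|=1}.
\]
\end{proposition}

Fix $L\ge1$. Set $I=\{0,\dots,L-1\}$, $W=\{0,\dots,L\}$, and $d(x)=\operatorname{dist}(x,\Z\setminus I)$. The map $\partial$ is a bijection from the subsets of $I$ to the even subsets of $W$, and $\partial(I\setminus X)=\partial X\triangle\{0,L\}$. Inserting $s_0s_L$ thus amounts to flipping the auxiliary chain on $I$. For $X\subset I$, define
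\[
\Delta(X):=\log Z(I\setminus X)-\log Z(X).
\]
When $X=\emptyset$, the cost of this flip grows with $L$. We will see that the third page makes $X$ random and disordered, so that the average cost stays bounded. We first show that $\Delta$ depends weakly on the sites which are deep inside $I$.

\begin{lemma}\label{lem:lip}
For every $X\subset I$ and $x\in I$,
\[
|\Delta(X\triangle\{x\})-\Delta(X)|\le\frac{48}{d(x)}+\frac{18}\lambda\,\mathbf 1_{d(x)=1}.
\]
\end{lemma}

\begin{proof}
Let $\Lambda_n=\{-n,\dots,n-1\}$. We claim that, along some sequence of integers $n\to\infty$,
\begin{equation}\label{eq:flip}
Z(\Lambda_n\setminus Y)/Z(\Lambda_n)\longrightarrow Z(Y)\qquad\text{for every }Y\subset I .
\end{equation}
Write $B=\partial Y$ and $\tau(n)=\av{s_0s_n}_2$. For $n>L$, the ratio in \eqref{eq:flip} equals $\av{s_Bs_{-n}s_n}_2/\tau(2n)$. It is at least $\av{s_B}_2$ by Griffiths' inequality.

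For the upper bound, recall the Gaussian inequality \cite{New75}, which states that $\av{s_xs_A}\le\sum_{u\in A}\av{s_xs_u}\av{s_{A\setminus\{u\}}}$. Applying it twice gives
\[
\av{s_Bs_{-n}s_n}_2\le\tau(2n)\av{s_B}_2+\sum_{u,v\in B}\tau(n+u)\,\tau(n-v).
\]
Griffiths' inequality yields $\tau(n\pm u)\le\tau(n)/\tau(u)$. It therefore suffices to show that $\liminf_n\tau(n)^2/\tau(2n)=0$.

The two-page system is a subgraph of $\Z^2$ with couplings at most $\beta_c$, so $\tau(n)\to0$. If $\tau(2n)\le R\,\tau(n)^2$ held for some $R$ and all large $n$, then $\tau$ would decay exponentially along a sequence of the form $(2^kn_0)_{k\ge0}$. This contradicts the bound $\tau(n)\ge t^2\Gamma(Kn)\ge\lambda/(2n)$, and \eqref{eq:flip} follows.

We may assume that $x\notin X$. Set $\Lambda'_n=\Lambda_n\setminus I$. Applying \eqref{eq:flip} to $I\setminus X$ and to $I\setminus(X\cup\{x\})$, we find that, along the same sequence,
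\[
\Delta(X\cup\{x\})-\Delta(X)=\lim_n\log\frac{Z(X\cup\{x\}\cup\Lambda_n')\,Z(X)}{Z(X\cup\{x\})\,Z(X\cup\Lambda_n')}.
\]
Adding the points $y\in\Lambda'_n$ one at a time expresses this logarithm as a sum of the quantities bounded in Proposition~\ref{prop:chain}. We conclude using $\sum_{y\notin I}|x-y|^{-2}\le4/d(x)$.
\end{proof}

We now attach the third page, keeping only its rungs indexed by $W$. Let $\av{\cdot}_3$ be the resulting state, and let $X$ be a random subset of $I$ with law
\begin{equation}\label{eq:law}
\PP[X=Y]\ \propto\ Z(Y)\,t^{|\partial Y|}\av{\sigma_{\partial Y}}_\HH .
\end{equation}
Expanding the product $\prod_{i\in W}(1+ts_i\sigma^3_i)$ gives
\begin{equation}\label{eq:rep}
\av{s_0s_L}_3=\E\big[Z(I\setminus X)/Z(X)\big]=\E\big[e^{\Delta(X)}\big].
\end{equation}
The next lemma says that one can flip almost all of $I$ without changing the law of $X$.

\begin{lemma}\label{lem:screen}
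One can couple $X$ with a random set $U\subset I$ in such a way that $X\triangle U$ has the same law as $X$ and, for every $x\in I$,
\[
\PP[x\notin U]\le d(x)^{-\lambda^2/8}.
\]
\end{lemma}

\begin{proof}
For $n\ge KL$, let $\mathcal G_n$ be the finite graph obtained from the system $\av{\cdot}_3$ by keeping the vertices whose coordinates are at most $n$ in absolute value. Let $\omega$ be the FK percolation configuration associated with the Ising model on $\mathcal G_n$. Given $\omega$, let $\eta$ be a uniform even subgraph of $\omega$. By \cite{GJ09}, $\eta$ follows the law of the high-temperature expansion: its probability is proportional to the product, over its edges, of the hyperbolic tangents of the couplings.

The indices of the page-$3$ rungs used by $\eta$ form an even subset of $W$, which we write as $\partial X(\eta)$. Note that $X(\eta\triangle\eta')=X(\eta)\triangle X(\eta')$. The law of $X(\eta)$ is the finite-volume version of \eqref{eq:law}.

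\emph{Construction of $U$.} Let $\mathcal P_n\subset\mathcal G_n$ consist of the pages $1$ and $3$, the spine vertices indexed by $W$, and the rungs from these vertices to these two pages. This is a connected plane graph. For $i\in I$, let $f_i$ be the face lying between the rungs with indices $i$ and $i+1$.

Every even subgraph of $\mathcal P_n$ is the boundary $b(F)$ of a unique set $F$ of bounded faces, and $X(b(F))=\{i:f_i\in F\}$. Since $b(F\cup F')\subset b(F)\cup b(F')$, there is a largest set $F(\omega)$ whose boundary is open in $\omega$. Define
\[
U:=\{i\in I:f_i\in F(\omega)\}.
\]
Given $\omega$, the map $\eta\mapsto\eta\triangle b(F(\omega))$ permutes the even subgraphs of $\omega$. Hence $X(\eta)\triangle U$ has the same law as $X(\eta)$.

\emph{Reduction to a determinant.} The event $\{x\notin U\}$ is decreasing and depends only on the edges of $\mathcal P_n$. By comparison between boundary conditions \cite{Gri06}, its probability is at most its probability $p_n(x)$ under the FK measure of the graph $\mathcal P_n$ alone.

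Let $\omega'$ be sampled from the latter measure, and let $\eta'$ be a uniform even subgraph of $\omega'$. If $x\notin U(\omega')$, then $x\notin X(\eta')$. If $x\in U(\omega')$, then the involution above shows that $x\in X(\eta')$ with conditional probability $\frac12$. Set $B=\{0,\dots,x\}$. Since $x\in X$ if and only if $|\partial X\cap B|$ is odd, we obtain
\[
p_n(x)=\E\big[(-1)^{|\partial X(\eta')\cap B|}\big].
\]
By \eqref{eq:pf}, as $n\to\infty$, the law of $A=\partial X(\eta')$ becomes proportional to $(\Pf\kappa_A)^2=\det\kappa_A$. Let $\Pi$ be the coordinate projection onto $B$, and let $O=(1-\kappa_W)(1+\kappa_W)^{-1}$. Then
\[
\lim_np_n(x)=\frac{\sum_{A\subset W}(-1)^{|A\cap B|}\det\kappa_A}{\sum_{A\subset W}\det\kappa_A}
=\frac{\det(1+\kappa_W-2\Pi\kappa_W)}{\det(1+\kappa_W)}=\det O_B .
\]

\emph{Bound on the determinant.} The matrix $O$ is orthogonal because $\kappa_W$ is antisymmetric. Let $R$ be its block with rows in $B$ and columns in $W\setminus B$, and let $\|\cdot\|_2$ be the Hilbert--Schmidt norm. We have
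\[
(\det O_B)^2=\det(1-RR^T)\le\exp(-\|R\|_2^2).
\]
By orthogonality, the two off-diagonal blocks of $O$ have the same norm, so that $\|[O,\Pi]\|_2^2=2\|R\|_2^2$. Moreover, $O=2(1+\kappa_W)^{-1}-1$, whence
\[
2[\kappa_W,\Pi]=-(1+\kappa_W)\,[O,\Pi]\,(1+\kappa_W).
\]
The operator norm satisfies $\|1+\kappa_W\|^2\le2$ by \eqref{eq:kappa}. Therefore $\|[\kappa_W,\Pi]\|_2\le\|[O,\Pi]\|_2$, and
\[
\|R\|_2^2\ge\sum_{i\in B}\sum_{j\in W\setminus B}\kappa_{ij}^2\ge\sum_{r=1}^{d(x)}r\,\frac{\lambda^2}{4r^2}\ge\frac{\lambda^2}4\log d(x).
\]
This gives $\lim_np_n(x)\le d(x)^{-\lambda^2/8}$. The pair $(X(\eta),U)$ takes finitely many values, and any subsequential limit of its law as $n\to\infty$ is a coupling with the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Take $(X,U)$ as in Lemma~\ref{lem:screen} and set $D=I\setminus U$. We have $I\setminus(X\triangle U)=X\triangle D$, and $\Delta$ changes sign under complementation in $I$. Hence
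\[
\E[\Delta(X)]=\E[\Delta(X\triangle U)]=-\E[\Delta(X\triangle D)].
\]
Flipping the sites of $D$ one at a time and using Lemmas~\ref{lem:lip} and~\ref{lem:screen}, we get
\begin{align*}
2\,|\E[\Delta(X)]|&\le\E\,|\Delta(X)-\Delta(X\triangle D)|\\
&\le\sum_{x\in I}\PP[x\notin U]\Big(\frac{48}{d(x)}+\frac{18}\lambda\mathbf 1_{d(x)=1}\Big)\\
&\le96\sum_{d\ge1}d^{-1-\lambda^2/8}+\frac{36}\lambda\ \le\ C\lambda^{-2}.
\end{align*}
By \eqref{eq:rep} and Jensen's inequality, $\av{s_0s_L}_3\ge\exp(-C\lambda^{-2})$, uniformly in $L$.

Now restore the deleted edges. Two spine spins whose distance is a multiple of $K$ have correlation at least $\exp(-C\lambda^{-2})$. Two spine spins at distance $1\le r<K$ have correlation at least $t^2\Gamma(r)\ge\lambda/C$. Griffiths' inequality then gives $M\ge C^{-1}\lambda\exp(-C\lambda^{-2})$. The claim follows since $\lambda\asymp g^4$.
\end{proof}

\begin{remark}
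The proof never requires the spine to be close to ordered at any scale. The third page only has to give $\PP[x\notin U]$ some power-law decay. An arbitrarily small power is enough, because the $1/r^2$ interaction makes the cost of a flip diverge only logarithmically.
\end{remark}

\subsection{Proof of Theorem~\ref{thm:main}(ii).}\label{sec:upper}

In this subsection all the rungs are present and the spins carry their original labels. We derive a mean-field bound from the GHS inequality \cite{GHS70}, in the spirit of \cite{TH84}. Set
\[
m=g^{-1}\exp\Big[-\frac1{4C_0Ng^2}\Big],\qquad m'=\frac m{2Ng},
\]
and take $g$ so small that $gm\le\frac12$. Let $m_v=m$ for vertices $v$ on the spine, and $m_v=m'$ for vertices on the boundary of a page. We write $\xi_v$ for the spin at $v$.

Fix $h\in(0,m/2)$ and a finite box. For $\theta\in[0,1]$, let $\av{\cdot}_\theta$ be the model with rung coupling $\theta g$, field $h+(1-\theta)Ngm'$ on the spine, and field $(1-\theta)gm$ on the boundaries of the pages.

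At $\theta=0$ the spine and the pages are independent. The spine spins have magnetization $\tanh(h+m/2)<m$. By (F3), the boundary spins have magnetization at most $C_0gm\log(1/gm)=m'/2$. So $\av{\xi_v}_0<m_v$ for every endpoint $v$ of a rung.

The GHS inequality gives
\[
\frac d{d\theta}\av{\xi_v}_\theta\le g\sum_{\text{rungs }uw}\Big(\av{\xi_v;\xi_u}_\theta\big(\av{\xi_w}_\theta-m_w\big)+\av{\xi_v;\xi_w}_\theta\big(\av{\xi_u}_\theta-m_u\big)\Big),
\]
where the semicolon denotes the covariance, which is nonnegative. All the magnetizations are thus non-increasing in $\theta$ as long as the bounds $\av{\xi_v}_\theta\le m_v$ hold. These bounds therefore persist up to $\theta=1$, which is the book with a field $h$ on its spine.

In this last model, $\av{s_0}$ is concave in $h$ by the GHS inequality, so $\sum_x\av{s_0;s_x}\le1/h$. It follows that $\sum_{x=1}^n\av{s_0s_x}\le nm^2+1/h$. By Griffiths' inequalities, the same bound holds in zero field. Letting the box grow, and then $n\to\infty$, gives $M(N,g,0)\le m^2$. \qed

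\section{Two pages as a long-range chain}\label{sec:chain}

This section proves Proposition~\ref{prop:chain}. We show that $Z(X)$ is a principal minor of a Toeplitz matrix, and that this matrix is close to a Cauchy matrix. The main step is then an entrywise estimate on the inverses of its principal submatrices, uniform in $X$.

\subsection{A determinantal formula.}

From now on, $O$ denotes the operator $(1-\kappa)(1+\kappa)^{-1}$ on $\ell^2(\Z)$, and $T_{ij}=-O_{i,j+1}$. The following computation is of the type introduced by Lieb, Schultz and Mattis \cite{LSM61}.

\begin{lemma}\label{lem:det}
For every finite $X\subset\Z$, we have $Z(X)=\det T_X$.
\end{lemma}

\begin{proof}
First keep only the rungs indexed by a finite interval $V\supset X\cup(X+1)$. Expand the rung factors, sum over the spine spins, and use \eqref{eq:pf}. The expectation of $s_A$ becomes
\begin{equation}\label{eq:ratio}
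\frac{\sum_{B\subset V}\Pf\kappa_B\,\Pf\kappa_{B\triangle A}}{\sum_{B\subset V}(\Pf\kappa_B)^2}.
\end{equation}
Consider the real fermionic Fock space with orthonormal basis $(e_B)_{B\subset V}$ and with creation and annihilation operators $c_i^\dagger$ and $c_i$. The operators $\mathsf a_i=c_i^\dagger+c_i$ and $\mathsf b_i=c_i^\dagger-c_i$ act by
\[
\mathsf a_ie_B=(-1)^{|\{j\in B:j<i\}|}e_{B\triangle\{i\}},\qquad
\mathsf b_ie_B=(-1)^{|\{j\in B:j\le i\}|}e_{B\triangle\{i\}} .
\]
Hence $\mathsf b_i\mathsf a_{i+1}e_B=e_{B\triangle\{i,i+1\}}$. For $A=\partial X$, the ratio \eqref{eq:ratio} is thus the normalized expectation of $\prod_{i\in X}\mathsf b_i\mathsf a_{i+1}$ in the Gaussian state
\[
\psi=\sum_{B\subset V}(\Pf\kappa_B)\,e_B=\exp\Big(\sum_{i<j}\kappa_{ij}c_i^\dagger c_j^\dagger\Big)e_\emptyset .
\]

This state satisfies $c_i\psi=\sum_j\kappa_{ij}c_j^\dagger\psi$. Equivalently, $\mathsf b_i\psi=\sum_jO^V_{ij}\mathsf a_j\psi$, where $O^V=(1-\kappa_V)(1+\kappa_V)^{-1}$. For $i\ne j$, the operators $\mathsf a_i\mathsf a_j$ and $\mathsf b_i\mathsf b_j$ are real and antisymmetric, so their expectations vanish. Since $\mathsf a_j^2=1$, the expectation of $\mathsf b_i\mathsf a_j=-\mathsf a_j\mathsf b_i$ is $-O^V_{ij}$. By Wick's theorem, \eqref{eq:ratio} equals $\det(-O^V_{i,j+1})_{i,j\in X}$.

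Finally, let $V\uparrow\Z$. Then $\kappa_V\to\kappa$ strongly, and $\|(1+\kappa_V)^{-1}\|\le1$ by antisymmetry. Hence $O^V\to O$ entrywise.
\end{proof}

\subsection{Comparison with a Cauchy matrix.}

\begin{lemma}\label{lem:cauchy}
If $K_0$ is large enough, there exist $c_0>0$ and $\gamma\in[\lambda,\frac14]$ such that
\begin{equation}\label{eq:almost}
c_0^{-1}T_{ij}=\frac{1+\rho_{ij}}{j-i+1-\gamma}\qquad\text{with}\qquad|\rho_{ij}|\le\frac{\gamma}{1000\,(1+|i-j|)^2}.
\end{equation}
\end{lemma}

\begin{proof}
The symbol of $O$ is $(1-\ii\lambda H)/(1+\ii\lambda H)=e^{-\ii\vartheta}$, where $\vartheta=2\arctan(\lambda H)$. In other words, $O_{ij}=o(j-i)$ with
\[
o(r)=\frac1{2\pi}\int_0^{2\pi}e^{-\ii\vartheta(k)}e^{-\ii rk}\,dk .
\]
By \eqref{eq:symbol}, we have $\vartheta(2\pi)=-\vartheta(0)$ and $\vartheta'(2\pi)=\vartheta'(0)$. Set
\[
\gamma=-\vartheta'(0),\qquad c_0=\frac{\sin\vartheta(0)}\pi=\frac{2\lambda}{1+\pi^2\lambda^2}.
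\]
Since $\lambda\le1/K$, \eqref{eq:symbol} also gives $\|\vartheta'+2\lambda\|_{C^2[0,2\pi]}\le C\lambda K^{-2}$. For $K_0$ large, it follows that $\lambda\le\gamma\le\frac14$ and $c_0\ge\lambda$.

An integration by parts yields
\[
-(r-\gamma)\,o(r)=c_0+\frac1{2\pi}\int_0^{2\pi}(\vartheta'(k)+\gamma)\,e^{-\ii\vartheta(k)}e^{-\ii rk}\,dk .
\]
The function $(\vartheta'+\gamma)e^{-\ii\vartheta}$ vanishes at $0$ and at $2\pi$, and its $C^2$ norm is at most $C\lambda K^{-2}$. Integrating by parts twice more, we see that the last integral is at most $C\lambda K^{-2}/(1+r^2)$ in absolute value.

Taking $r=j+1-i$ gives the identity in \eqref{eq:almost}, with $|\rho_{ij}|\le C_1K^{-2}(1+|i-j|)^{-2}$ for a constant $C_1$ which does not depend on $K_0$. To conclude, note that $K^{-2}=\lambda/(\alpha t^2K)\le\gamma/(\alpha K_0)$, and choose $K_0\ge1000\,C_1/\alpha$.
\end{proof}

This lemma is the reason for deleting rungs. The dilution makes $\gamma$ of order $1/K$, but it makes the error $\rho$ of order $1/K^2$.

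\subsection{Inverting an almost Cauchy matrix.}

Set $\delta=1-\gamma\in[\frac34,1)$ and $\Cy_{ij}=(j-i+\delta)^{-1}$. The entries $\Cy_{i,i-1}=-1/\gamma$ are large. The others satisfy
\begin{equation}\label{eq:entries}
|\Cy_{ij}|\le\tfrac43\quad\text{for }j\ne i-1,\qquad\qquad\sum_{j\ne i-1}\Cy_{ij}^2\le6 .
\end{equation}
The inverse of a Cauchy matrix is again a Cauchy matrix, up to diagonal factors. We show that this property survives the perturbation, with a bounded multiplicative error in each entry. The starting point is the classical displacement identity for structured matrices \cite{KKM79}.

\begin{lemma}\label{lem:inverse}
Let $X\subset\Z$ be finite, and let $\gamma\in(0,\frac14]$ and $\varepsilon=\gamma/1000$. Consider the matrix $S_{ij}=(1+\rho_{ij})\Cy_{ij}$, $i,j\in X$, where $|\rho_{ij}|\le\varepsilon(1+|i-j|)^{-2}$. Then $S$ is invertible, and there are positive numbers $u_x$ and $v_y$ such that
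\begin{equation}\label{eq:inverse}
(S^{-1})_{xy}=u_xv_y\,\Cy_{yx}\,(1+e_{xy})\qquad\text{with }|e_{xy}|\le\tfrac12,\quad\text{for all }x,y\in X.
\end{equation}
\end{lemma}

\begin{proof}
All indices range over $X$. Let $\mathsf D$ be the diagonal matrix with entries $\mathsf D_{ii}=i$, and let $\mathbf 1$ be the constant vector. Then $S\mathsf D-\mathsf DS+\delta S=\mathbf 1\mathbf 1^T+\rho$. When $S$ is invertible, set $G=S^{-1}$, $u=G\mathbf 1$ and $v=G^T\mathbf 1$. Multiplying the identity by $G$ on both sides gives
\begin{equation}\label{eq:disp}
(x-y+\delta)\,G_{xy}=u_xv_y+(G\rho G)_{xy}.
\end{equation}
Call $\rho$ \emph{good} if $S$ is invertible, $u$ and $v$ are positive, and the numbers $e_{xy}:=(G\rho G)_{xy}/(u_xv_y)$ satisfy $|e_{xy}|\le\frac12$. By \eqref{eq:disp}, the formula \eqref{eq:inverse} holds whenever $\rho$ is good. We will show that $s\rho$ is good for every $s\in[0,1]$, by continuity in $s$.

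\emph{Step 1: $\rho=0$ is good.} The matrix $S$ is invertible by Cauchy's determinant formula. The partial fraction expansion of $z\mapsto\prod_{j}\frac{j-z}{j+\delta-z}$ shows that the solution of $Su=\mathbf 1$ is
\[
u_j=\delta\prod_{k\ne j}\Big(1-\frac\delta{k-j}\Big)>0 .
\]
By \eqref{eq:disp}, the relation $(SG)_{ii}=1$ reads $v_i\sum_ju_j\Cy_{ij}^2=1$. Hence $v_i>0$.

\emph{Step 2: a sum rule.} In Steps 2 to 4, we assume that $\rho$ is good. Set $w_{ij}=v_iu_j\Cy_{ij}^2>0$. Then
\[
S_{ij}G_{ji}=w_{ij}(1+\rho_{ij})(1+e_{ji})\in[\tfrac14w_{ij},\,3w_{ij}].
\]
The numbers $S_{ij}G_{ji}$ sum to $1$ along each row and each column. Consequently,
\begin{equation}\label{eq:sumrule}
\text{every row sum and every column sum of }w\text{ lies in }[\tfrac13,4].
\end{equation}

\emph{Step 3: rows containing a large entry.} Suppose that $i-1$ and $i$ both belong to $X$. We claim that
\begin{equation}\label{eq:gain}
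\sum_{j\ne i-1}w_{ij}\le48\gamma .
\end{equation}
Since $Su=\mathbf 1$, we have $\sum_j(S_{ij}-S_{i-1,j})u_j=0$. With $z=j-i+\delta$,
\[
S_{ij}-S_{i-1,j}=\frac{1+(z+1)\rho_{ij}-z\rho_{i-1,j}}{z(z+1)},
\]
and the numerator is within $3\varepsilon$ of $1$. For $j\ne i-1$ we have $z/(z+1)\ge\frac13$, so this difference is at least $\frac16\Cy_{ij}^2$. For $j=i-1$ we have $z(z+1)=-\gamma\delta$, so it is at least $-2/\gamma$. Therefore
\[
\sum_{j\ne i-1}u_j\Cy_{ij}^2\le12\,u_{i-1}/\gamma .
\]
After multiplication by $v_i$, the right-hand side becomes $12\gamma\,w_{i,i-1}$. Now \eqref{eq:gain} follows from \eqref{eq:sumrule}.

\emph{Step 4: the bound on $e$ improves itself.} Set $\mu_{ij}=v_i|\rho_{ij}|u_j$. Since $|\rho_{ij}|\le\varepsilon\Cy_{ij}^2$, we have $\mu_{ij}\le\varepsilon w_{ij}$. All row and column sums of $\mu$ are thus at most $4\varepsilon$, and so is its operator norm, by Schur's test. Furthermore, $\mu_{i,i-1}\le\varepsilon\gamma^2w_{i,i-1}\le\varepsilon\gamma$. Together with \eqref{eq:gain}, this shows that
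\begin{equation}\label{eq:row}
\sum_j\mu_{ij}\le49\,\varepsilon\gamma\qquad\text{whenever }i-1,\,i\in X .
\end{equation}
Inserting \eqref{eq:inverse} in the definition of $e_{xy}$, we obtain
\[
|e_{xy}|\le\frac94\sum_{i,j}|\Cy_{ix}|\,\mu_{ij}\,|\Cy_{yj}| .
\]
We split this sum into three parts.
\begin{itemize}
\item[-] The terms with $i=x+1$ contribute at most $\gamma^{-2}\cdot49\varepsilon\gamma$, by \eqref{eq:row}.
\item[-] The terms with $i\ne x+1$ and $j=y-1$ contribute at most $\frac43\cdot4\varepsilon\cdot\gamma^{-1}$, by \eqref{eq:entries} and the bound on column sums.
\item[-] The remaining terms contribute at most $6\cdot4\varepsilon$, by \eqref{eq:entries} and the bound on the operator norm.
\end{itemize}
Altogether, $|e_{xy}|\le140\,\varepsilon/\gamma<\frac14$.

\emph{Step 5: conclusion.} The set of $s\in[0,1]$ for which $s\rho$ is good contains $0$ by Step 1, and it is open by Step 4. It is also closed. Indeed, on this set Step 2 gives $|G_{ji}|\le1/|S_{ij}|\le2/|\Cy_{ij}|$. At a limit point, the matrix $S$ is therefore invertible and $G$, $u$, $v$ converge. The lower bounds in \eqref{eq:sumrule} prevent the coordinates of $u$ and $v$ from tending to $0$, and the bound on $e$ passes to the limit. Hence $\rho$ is good.
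\end{proof}

\subsection{Proof of Proposition~\ref{prop:chain}.}

Let $X=Y\cup\{x,y\}$. By Lemma~\ref{lem:cauchy}, we may apply Lemma~\ref{lem:inverse} to $S=c_0^{-1}T_X$. Write $G=S^{-1}$. By Lemma~\ref{lem:det} and Jacobi's formula for the minors of an inverse,
\[
\frac{Z(Y\cup\{x,y\})\,Z(Y)}{Z(Y\cup\{x\})\,Z(Y\cup\{y\})}=\frac{G_{xx}G_{yy}-G_{xy}G_{yx}}{G_{xx}G_{yy}} .
\]
When we substitute \eqref{eq:inverse}, the factors $u$ and $v$ cancel, and the right-hand side becomes
\[
1+\frac{\delta^2}{|x-y|^2-\delta^2}\cdot\frac{(1+e_{xy})(1+e_{yx})}{(1+e_{xx})(1+e_{yy})} .
\]
The last fraction lies in $[\frac19,9]$. The first one is positive. It is at most $\frac43|x-y|^{-2}$ if $|x-y|\ge2$, and at most $1/\gamma\le1/\lambda$ if $|x-y|=1$. The inequality $\log(1+z)\le z$ completes the proof. \qed

\end{document}
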